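\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ejem}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\OO}{{\mathcal O}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\qq}{{\mathfrak q}}
\newcommand{\vp}{\varpi}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Sheafy Tate Rings Are Strongly Sheafy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G22, 13J07, 13D07}
\keywords{Adic spaces, sheafy Huber rings, stable uniformity, flattening}

\begin{abstract}
A Tate ring is sheafy if the structure presheaf of its adic spectrum is a sheaf. We prove that if $A$ is sheafy, then so are the Tate algebras $A\langle T_1,\dots,T_n\rangle$ and the finite \'etale $A$-algebras. More generally, sheafiness passes to completions of flat algebras of finite presentation and to base changes of flat morphisms of affinoid algebras. We also prove that stable uniformity passes to completions of flat algebras of finite presentation with geometrically reduced fibres, in particular to Tate algebras and finite \'etale algebras. It follows that smooth morphisms of analytic adic spaces admit arbitrary base change. Finally, we show that sheafiness can be lost after an extension of the ground field.
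\end{abstract}

\maketitle

\section*{Introduction}

A (complete) Tate ring $A$ is called \emph{sheafy} if the structure presheaf of $\Spa(A,A^+)$ is a sheaf. These rings are the local pieces of analytic adic spaces. Not every Tate ring is sheafy, but several large classes are: strongly noetherian rings (\cite{Hu2}), perfectoid rings (\cite{Scholze}, \cite{KL}) and, more generally than the latter, \emph{stably uniform} rings, those in whose rational localizations the power-bounded elements form a bounded set (\cite{BV}, \cite{Mihara}). To do geometry over $A$ one needs \'etale and smooth morphisms, and this leads to two questions. If $A$ is sheafy, is every finite \'etale $A$-algebra sheafy? Is $A$ \emph{strongly sheafy}, that is, are all the rings $A\langle T_1,\dots,T_n\rangle$ sheafy? The same two questions arise for stable uniformity. They are discussed in \cite{Kedlaya} and \cite{HK} and, to our knowledge, have remained open. The difficulty has been avoided by passing to pre-adic spaces (\cite{KL}) or derived structure sheaves (\cite{BK}), or by working in special classes stable under these operations, such as the sousperfectoid rings of Hansen and Kedlaya (\cite{HK}). The aim of this paper is to answer all four questions affirmatively, for every Tate ring.

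In section 2 we translate sheafiness into a statement about $\Tor$. Let $A_0$ be a ring of definition of $A$, let $\vp\in A_0$ be a pseudo-uniformizer and let $R\to A_0$ be a homomorphism from a finitely generated $\ZZ[\vp]$-algebra without $\vp$-torsion. We say that an $R$-module $M$ is \emph{transversal} to $A$ if each $\Tor_i^R(A/A_0,M)$, $i>0$, is killed by a power of $\vp$. If $A$ is sheafy, the charts of the admissible blow-ups of $R$ are transversal (Proposition \ref{charts}). This is an integral form of a known fact: for a sheafy ring the ideals defining rational localizations are closed, and derived and ordinary localizations agree (\cite{Kedlaya}, \cite{BK}). The new step is Theorem \ref{transversal}: \emph{every} finitely generated $R$-algebra which is flat after inverting $\vp$ is then transversal. The main ingredient is the flattening theorem of Raynaud and Gruson (\cite{RG}), which we apply over $R$, so that no finiteness property of $A$ is needed. Admissible blow-ups were used to prove sheafiness, under a noetherian hypothesis, by Zavyalov (\cite{Zavyalov}).

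Section 3 is devoted to sheafiness. The main results are Theorem \ref{main} and Corollary \ref{examples}. They apply to Tate algebras, to all finite locally free algebras, \'etale or not, and in general to completions of flat algebras of finite presentation. With the flattening theorem of Bosch and L\"utkebohmert (\cite{BL}), the same proof covers base changes of flat morphisms of affinoid algebras.

Section 4 deals with stable uniformity (Theorem \ref{uniform}). Here flatness is not enough, and one must ask for geometrically reduced fibres. The proof combines section 3 with the reduced fibre theorem of Bosch, L\"utkebohmert and Raynaud (\cite{BLR}).

In section 5 we draw the consequences for adic spaces: smooth morphisms, and flat morphisms of rigid spaces, can be pulled back to any analytic adic space (Theorem \ref{products}). We also see that a finiteness hypothesis is necessary, since sheafiness is not preserved by extension of the ground field (Example \ref{field}).

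We work only with Tate rings. This is no restriction for analytic adic spaces, which are locally spectra of Tate rings. We make no claim about non-analytic Huber rings.

\section{Preliminaries}

In this section we fix the notation and state the results that will be used. The references for adic spaces are \cite{Hu1} and \cite{Hu2}. All rings are commutative algebras over the polynomial ring $\ZZ[\vp]$, and torsion always means $\vp$-power torsion.

\subsection{Negligible modules}

\begin{defn}
A module is \emph{negligible} if it is killed by some power of $\vp$. A homomorphism is an \emph{isogeny} if its kernel and cokernel are negligible.
\end{defn}

Negligible modules are stable under subquotients and extensions. A homomorphism $u$ of $R$-modules is an isogeny if and only if there are a homomorphism $v$ and an integer $n$ such that $uv$ and $vu$ are multiplication by $\vp^n$. Hence $R$-linear functors preserve isogenies and negligible modules.

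For a module $M$, we denote by $\wh M$ or $M^\wedge$ the $\vp$-adic completion of the quotient of $M$ by its torsion. We give $\wh M[1/\vp]$ the topology in which the $\vp^n\wh M$ are a basis of neighborhoods of zero. Put
\[ Q(M)=M\otimes_{\ZZ[\vp]}\bigl(\ZZ[\vp^{\pm1}]/\ZZ[\vp]\bigr)=\wh M[1/\vp]/\wh M. \]
One has $Q(M\otimes_RN)=Q(M)\otimes_RN$. Moreover $\wh M/\vp^n\wh M$ is the kernel of $\vp^n$ on $Q(M)$, so a homomorphism which induces an isomorphism on $Q$ induces one on completions.

\begin{prop}\label{banach}
Let $C$ be a bounded complex of modules and $V=\wh C[1/\vp]$. Then $V$ is exact if and only if $Q(C)$ has negligible cohomology. In this case each differential of $V$ is open onto its image.
\end{prop}

\begin{proof}
We may assume that $C=\wh C$. If $V$ is exact, the images of its differentials are closed. By the open mapping theorem (\cite{Hu2}, Lemma 2.4) there is an $N$ such that $\vp^N(C^i\cap\ker d)\subseteq dC^{i-1}$ for all $i$. Hence $H^{i-1}(Q(C))=H^i(C)$ is negligible.

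Conversely, assume that $\vp^N$ kills the cohomology of $Q(C)=V/C$. If $y\in V^{i-1}$ and $dy\in C^i$, then $\vp^Ny\in C^{i-1}+dV^{i-2}$, so $dy\in d(\vp^{-N}C^{i-1})$. Thus $d$ is open onto its image, which is therefore complete, hence closed. If $z\in V^i$ is a cocycle, then $\vp^{N-k}z\in C^i+dV^{i-1}$ for every $k$. So $z$ belongs to the closure of $dV^{i-1}$.
\end{proof}

\subsection{Tate rings}

By a \emph{Tate ring} we mean a ring $A=A_0[1/\vp]$, where $A_0$ is torsion-free and $\vp$-adically complete and separated, with the topology defined above. Such an $A_0$ is called a \emph{ring of definition}. Let $A^+$ be a ring of integral elements and $X=\Spa(A,A^+)$. If $f_0,\dots,f_n\in A$ generate the unit ideal, the subsets
\[ U_j=\{x\in X:\ |f_i(x)|\leq|f_j(x)|\text{ for all }i\} \]
form the \emph{standard covering} generated by $f=(f_0,\dots,f_n)$. The rational subsets of $X$ are the members of the standard coverings. The ring $\OO_X(U_j)$ has the completion of $A_0[f_0/f_j,\dots,f_n/f_j]\subseteq A[1/f_j]$ as a ring of definition. It is called a \emph{rational localization} of $A$, and it does not depend on $A^+$. We shall use the following facts.

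\begin{enumerate}
\item[(H1)] Every open covering of $X$ is refined by a standard covering (\cite{Hu2}, Lemma 2.6).
\item[(H2)] The subsets $U_j$ do not change under small perturbations of the $f_i$ (\cite{Hu1}, Lemma 3.10).
\item[(H3)] A rational subset $U$ is identified with $\Spa(\OO_X(U),\OO_X^+(U))$, compatibly with rational subsets and structure presheaves (\cite{Hu2}, Lemma 1.5).
\item[(H4)] If $A$ has a noetherian ring of definition, or is an affinoid algebra over a non-archimedean field, then $\OO_X$ is a sheaf and the augmented \v Cech complex of each standard covering is exact (Tate and Huber; \cite{Hu2}, Theorem 2.2).
\end{enumerate}

\begin{defn}
We say that $A$ is \emph{sheafy} if $\OO_X$ is a sheaf for some $A^+$. We say that $A$ is \emph{uniform} if its subring $A^\circ$ of power-bounded elements is bounded, and \emph{stably uniform} if all its rational localizations are uniform.
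\end{defn}

It is known that the choice of $A^+$ is irrelevant, and this also follows from Theorem \ref{main}. By (H3), a rational localization of a sheafy ring is sheafy. If $A$ is sheafy, the map $A\to\prod_j\OO_X(U_j)$ is injective with closed image, so it is a topological embedding by the open mapping theorem.

\subsection{Models and flattening}

\begin{defn}
Let $S$ be a torsion-free ring. A sequence $f=(f_0,\dots,f_n)$ in $S$ is \emph{admissible} if $f_0$ is a power of $\vp$. For $\emptyset\neq J\subseteq\{0,\dots,n\}$, put $f_J=\prod_{j\in J}f_j$ and
\[ S_J=S[\,f_i/f_j:\ 0\leq i\leq n,\ j\in J\,]\subseteq S[1/\vp f_J]. \]
We write $S_j=S_{\{j\}}$, and we denote by $C(S,f)$ the augmented \v Cech complex
\[ 0\to S\to\prod_{|J|=1}S_J\to\prod_{|J|=2}S_J\to\cdots\to S_{\{0,\dots,n\}}\to0. \]
\end{defn}

The $S_j$ are the charts of the blow-up of the ideal $(f_0,\dots,f_n)$. One has $S_J[1/\vp]=S[1/\vp f_J]$, and $S_J$ is a localization of $S_j$ for each $j\in J$.

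We shall treat two cases at the same time.

\begin{defn}
In the \emph{algebraic case}, a \emph{model} is a torsion-free finitely generated $\ZZ[\vp]$-algebra. A morphism of models $R\to S$ is \emph{generically flat} if $R[1/\vp]\to S[1/\vp]$ is flat.

In the \emph{rigid case}, we fix a complete non-archimedean field $K$ with $0<|\vp|<1$. A \emph{model} is a torsion-free $K^\circ$-algebra $S$ such that $S/\vp S$ is finitely generated over $K^\circ$. A morphism of models $R\to S$ (a $K^\circ$-algebra homomorphism) is \emph{generically flat} if the morphism of affinoid algebras $\wh R[1/\vp]\to\wh S[1/\vp]$ is flat.
\end{defn}

In both cases, a torsion-free finitely generated algebra over a model is a model, and (H4) applies to $\wh S[1/\vp]$ for every model $S$. Open immersions are flat and flatness is stable under base change, both for schemes and for rigid spaces. So if $R\to S$ is generically flat, the same is true of $R\to S_J$ and of $R[y_1,\dots,y_m]\to S[y_1,\dots,y_m]$.

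\begin{prop}\label{cech}
If $S$ is a model and $f$ is an admissible sequence in $S$, then $C(S,f)$ has negligible cohomology.
\end{prop}

\begin{proof}
The terms of $C=C(S,f)$ are torsion-free. The complex $C[1/\vp]$ is exact, since it is the \v Cech complex of a Zariski covering of $\Spec S[1/\vp]$. Hence $H^i(C)=H^{i-1}(Q(C))$. On the other hand $\wh C[1/\vp]$ is the \v Cech complex of a standard covering, which is exact by (H4). Now apply Proposition \ref{banach}.
\end{proof}

\begin{thm}[Flattening]\label{flattening}
Let $R\to S$ be a generically flat morphism of models. There is an admissible sequence in $R$ such that, forming the charts of $R$ and $S$ with this sequence and its image, $S_j/\vp S_j$ is flat over $R_j/\vp R_j$ for every $j$.
\end{thm}

This says that the strict transform of $S$ under a suitable admissible blow-up of $R$ is flat. Recall that the strict transform is the blow-up of the extended ideal. The algebraic case is \cite{RG}, Premi\`ere partie, Th\'eor\`eme 5.2.2, and the rigid case is \cite{BL}, Theorem 5.2.

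\section{Transversality}

Let $A$ be a Tate ring, $A_0$ a ring of definition, $R$ a model and $R\to A_0$ a homomorphism. We put $Q=Q(A_0)=A/A_0$. For each $R$-algebra $S$ we have a Tate ring
\[ A_S=(A_0\otimes_RS)^\wedge[1/\vp]. \]
We always take $(A_0\otimes_RS)^\wedge$ as its ring of definition, so that the quotient of $A_S$ by this ring is $Q\otimes_RS$. It follows that $(A_S)_{S'}=A_{S'}$ for any $S$-algebra $S'$. The Tate ring $A_S$ does not change if $A_0$ is replaced by a larger ring of definition, since the inclusion between the two is an isogeny.

If $S$ is a model, an admissible sequence $f$ in $S$ generates a standard covering $\{U_j\}$ of any adic spectrum of $A_S$. By the description of rational localizations,
\begin{equation}\label{sections}
\OO\Bigl(\bigcap_{j\in J}U_j\Bigr)=A_{S_J}.
\end{equation}

\subsection{Basic properties}

\begin{defn}
An $R$-module $M$ is \emph{transversal to $A$} (over $R$) if $\Tor_i^R(Q,M)$ is negligible for each $i>0$.
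\end{defn}

The power of $\vp$ is allowed to depend on $i$. Transversality is invariant under isogenies.

\begin{prop}\label{resolution}
Let $0\to M\to M^0\to\cdots\to M^n\to0$ be a complex of $R$-modules with negligible cohomology. If $M^0,\dots,M^n$ are transversal to $A$, then so is $M$, and the complex still has negligible cohomology after applying $Q\otimes_R-$.
\end{prop}

\begin{proof}
Let $Z^i\subseteq M^i$ be the cocycles and $B^i\subseteq Z^i$ the coboundaries. The maps $B^i\to Z^i$ and $M\to Z^0$ are isogenies, and $Z^n=M^n$. Consider the exact sequences
\[ 0\to Z^i\to M^i\to B^{i+1}\to0. \]
If $Z^{i+1}$ is transversal, so is $B^{i+1}$, and then so is $Z^i$ by the long exact sequence of $\Tor$. By descending induction, all the $Z^i$ and $B^i$ are transversal, and so is $M$. In particular $\Tor_1^R(Q,B^{i+1})$ is negligible, so each of these sequences remains exact up to negligible modules after tensoring by $Q$. Splicing them gives the second statement.
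\end{proof}

\begin{prop}\label{transitive}
Let $R\to R'$ be a morphism of models such that $R'$ is transversal to $A$, and let $M$ be an $R'$-module.
\begin{enumerate}
\item If $M$ is transversal to $A_{R'}$ over $R'$, then it is transversal to $A$ over $R$.
\item This is the case if $M$ is torsion-free and $M/\vp M$ is flat over $R'/\vp R'$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) In the spectral sequence
\[ E^2_{p,q}=\Tor_p^{R'}\bigl(\Tor_q^R(Q,R'),M\bigr)\Longrightarrow\Tor_{p+q}^R(Q,M), \]
the terms with $q>0$ are negligible by the hypothesis on $R'$. The terms with $q=0$ and $p>0$ are negligible by the hypothesis on $M$.

(2) If $N$ is an $R'$-module killed by $\vp$, then
\[ \Tor_p^{R'}(N,M)=\Tor_p^{R'/\vp R'}(N,M/\vp M)=0\qquad(p>0), \]
because $R'$ and $M$ are torsion-free. By extensions and filtered colimits, $\Tor_p^{R'}(N,M)=0$ for every torsion module $N$ and every $p>0$. Take $N=Q\otimes_RR'$.
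\end{proof}

\subsection{Transversality over a sheafy ring}

The following estimate is the one place where the sheaf property is used. It is a form of the closedness of the ideals of a Laurent covering proved by Kedlaya (\cite{Kedlaya}, Lecture 1).

\begin{prop}\label{laurent}
Assume that $A$ is sheafy. Let $a\in A_0$ and $m\geq0$, and let $h$ be one of the polynomials $\vp^mT-a$, $\vp^m-aT$. Then the kernel of multiplication by $h$ on $Q[T]$ is negligible.
\end{prop}

\begin{proof}
We prove this for $Q[T^{\pm1}]$. Changing $T$ into $T^{-1}$, it is enough to treat $h=\vp^mT-a$. Put $g=a/\vp^m$. We must find an $N$ such that, for $x\in A[T^{\pm1}]$,
\[ (T-g)x\in A_0[T^{\pm1}]\quad\Longrightarrow\quad x\in\vp^{-N}A_0[T^{\pm1}]. \]
Write $x=\sum x_kT^k$ and $(T-g)x=\sum y_kT^k$, so that $y_k=x_{k-1}-gx_k\in A_0$. Let $A\langle g\rangle$ and $A\langle1/g\rangle$ be the rings of the subsets $|g|\leq1$ and $|g|\geq1$. By telescoping one has the finite sums
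\[ x_k=\sum_{i\geq0}g^iy_{k+1+i}\ \text{ in }A\langle g\rangle,\qquad
x_k=-\sum_{i\geq0}g^{-i-1}y_{k-i}\ \text{ in }A\langle1/g\rangle. \]
Hence the image of $x_k$ in $A\langle g\rangle\times A\langle1/g\rangle$ lies in $A_0[g]^\wedge\times A_0[1/g]^\wedge$, a bounded set which does not depend on $x$ or $k$. Since $A\to A\langle g\rangle\times A\langle1/g\rangle$ is a topological embedding, the preimage of this set is contained in some $\vp^{-N}A_0$.
\end{proof}

\begin{prop}\label{charts}
Assume that $A$ is sheafy. For any admissible sequence $f$ in $R$, the charts $R_j$ are transversal to $A$.
\end{prop}

\begin{proof}
One obtains $R_j$ from $R$ by adjoining first $f_0/f_j$ and then the other $f_i/f_j$, one at a time. After the first step $f_j$ divides a power of $\vp$. So each step replaces a model $R'$ by the torsion-free quotient $R''$ of $R'[T]/(h)$, where $h=\vp^m-aT$ or $h=\vp^mT-a$, with $a\in R'$. Each $A_{R''}$ is a rational localization of $A_{R'}$, so all these Tate rings are sheafy. By Proposition \ref{transitive} it suffices to treat one step, and we may assume that $R'=R$.

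Since the leading or the constant coefficient of $h$ is a power of $\vp$, multiplication by $h$ is injective on $R[1/\vp][T]$. By the snake lemma, the torsion of $R[T]/(h)$ is the kernel of $h$ on $Q(R)[T]$. This kernel is negligible, by Proposition \ref{laurent} applied to the sheafy ring $\wh R[1/\vp]$. Hence $R[T]/(h)\to R''$ is an isogeny.

Finally, $R[T]\xrightarrow{h}R[T]$ is a free resolution of $R[T]/(h)$ over $R$. So $\Tor_i^R(Q,R[T]/(h))$ vanishes for $i>1$, and for $i=1$ it is the kernel of $h$ on $Q[T]$. This is negligible by Proposition \ref{laurent} applied to $A$.
\end{proof}

\begin{thm}\label{transversal}
Assume that $A$ is sheafy. If $R\to S$ is a generically flat morphism of models, then $S$ is transversal to $A$.
\end{thm}

\begin{proof}
Let $f$ be an admissible sequence in $R$ as in Theorem \ref{flattening}. Given $J$, choose $j\in J$. Since $S_J$ is a localization of $S_j$, the ring $S_J/\vp S_J$ is flat over $R_j/\vp R_j$. By Propositions \ref{charts} and \ref{transitive}, $S_J$ is transversal to $A$. The complex $C(S,f)$ has negligible cohomology by Proposition \ref{cech}, so $S$ is transversal by Proposition \ref{resolution}.
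\end{proof}

\begin{cor}\label{exact}
Under the hypotheses of Theorem \ref{transversal}, the complex $Q\otimes_RC(S,f)$ has negligible cohomology for every admissible sequence $f$ in $S$.
\end{cor}

\begin{proof}
Each $R\to S_J$ is generically flat, so each $S_J$ is transversal to $A$ by the theorem. Apply Propositions \ref{cech} and \ref{resolution}.
\end{proof}

\section{Sheafy rings}

We keep the notation of section 2. Given $a_1,\dots,a_m\in A_0$, we may replace $R\to S$ by $R[y_1,\dots,y_m]\to S[y_1,\dots,y_m]$, sending $y_i$ to $a_i$. We call this \emph{adjoining variables}. It preserves generic flatness, and it changes neither $A_0\otimes_RS$ nor $A_S$.

\begin{prop}\label{approx}
Let $R\to S$ be a morphism of models, $B=A_S$ and $Y=\Spa(B,B^+)$. After adjoining variables, any given standard covering of $Y$, with the empty set added, is generated by an admissible sequence in $S$. In particular, after adjoining variables, any given rational localization of $B$ is of the form $A_{S_j}$.
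\end{prop}

\begin{proof}
Let the covering be generated by $f_1,\dots,f_n\in B$. Multiplying them by a power of $\vp$ and using (H2), we may assume that they come from $A_0\otimes_RS$. They involve finitely many elements of $A_0$, so after adjoining variables they come from $S$. Write $1=\sum b_if_i$ in $B$ and choose $N\geq0$ such that $\vp^Nb_i\in B^+$ for all $i$. Then $\max_i|f_i|\geq|\vp^N|$ at every point of $Y$. Put $f_0=\vp^{N+1}$. In the covering generated by $(f_0,\dots,f_n)$, the subset $U_0$ is empty and the other subsets are the given ones. The last statement follows from \eqref{sections}.
\end{proof}

\begin{thm}\label{main}
Let $A$ be a sheafy Tate ring, $R\to S$ a generically flat morphism of models and $R\to A_0$ a homomorphism. Then $B=A_S$ is sheafy. More precisely, for every ring of integral elements $B^+$, the structure presheaf of $Y=\Spa(B,B^+)$ is a sheaf of topological rings.
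\end{thm}

\begin{proof}
Consider a standard covering of $Y$. By Proposition \ref{approx} we may assume that it is generated by an admissible sequence $f$ in $S$. Put $C=A_0\otimes_RC(S,f)$. By \eqref{sections}, the augmented \v Cech complex of the covering is $\wh C[1/\vp]$. The complex $Q(C)=Q\otimes_RC(S,f)$ has negligible cohomology by Corollary \ref{exact}. By Proposition \ref{banach}, the \v Cech complex is exact and $B\to\prod_j\OO_Y(U_j)$ is a topological embedding.

By Proposition \ref{approx}, each rational localization of $B$ again comes from a generically flat morphism of models. So, by (H3), the same conclusion holds for every standard covering of every rational subset of $Y$.

Now take any covering of a rational subset $U$ by rational subsets. By (H1) it is refined by a standard covering of $U$. Hence $\OO_Y(U)$ embeds topologically in the product of the rings of the covering, and in particular $\OO_Y$ is separated. A compatible family of sections on the covering glues on the standard refinement, and by separatedness the resulting section restricts to the given family. Thus $\OO_Y$ is a sheaf on the basis of rational subsets. Its value on any open subset is by definition the limit over the rational subsets contained in it, so $\OO_Y$ is a sheaf.
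\end{proof}

Let us state the theorem without reference to models.

\begin{defn}
Let $P$ be an $A$-algebra of finite type. A \emph{completion} of $P$ is a Tate ring $\wh{P_0}[1/\vp]$, where $P_0\subseteq P$ is a finitely generated $A_0$-subalgebra with $P_0[1/\vp]=P$.
\end{defn}

\begin{prop}\label{descent}
Let $P$ be a flat $A$-algebra of finite presentation. Any completion of $P$ is of the form $A_S$, for a generically flat morphism of models $R\to S$ in the algebraic case. If $A\to P$ has geometrically reduced fibres, one can assume the same of $R[1/\vp]\to S[1/\vp]$.
\end{prop}

\begin{proof}
Let $P_0=A_0[t_1,\dots,t_n]$. The ring $A$ is the filtered union of the rings $R[1/\vp]$, where $R$ runs over the finitely generated $\ZZ[\vp]$-subalgebras of $A_0$. For $R$ large enough, a finite presentation of $P$ on the generators $t_i$ is defined over $R[1/\vp]$. Thus $P=A\otimes_{R[1/\vp]}P'$, with $P'$ generated by the $t_i$. Enlarging $R$, we may assume that $P'$ is flat over $R[1/\vp]$ (\cite{EGA}, 11.2.6). We may also assume that it has geometrically reduced fibres if $P$ has, because this condition is constructible (\cite{EGA}, 9.7.7 and 8.3.4). Put $S=R[t_1,\dots,t_n]\subseteq P'$. The torsion-free quotient of $A_0\otimes_RS$ is its image in $P$, which is $P_0$.
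\end{proof}

\begin{cor}\label{examples}
Let $A$ be a sheafy Tate ring. The following Tate rings are sheafy:
\begin{enumerate}
\item Any completion of a flat $A$-algebra of finite presentation.
\item The rings $A\langle T_1,\dots,T_n\rangle$. That is, $A$ is strongly sheafy.
\item Any finite locally free $A$-algebra with its canonical topology, in particular any finite \'etale $A$-algebra.
\item The ring $A\,\wh\otimes_E\,F$, where $E\to F$ is a flat morphism of affinoid algebras over a non-archimedean field $K$ and $E\to A$ is a continuous homomorphism.
\end{enumerate}
\end{cor}

\begin{proof}
(1) follows from Proposition \ref{descent} and Theorem \ref{main}, and (2) is the case $P_0=A_0[T_1,\dots,T_n]$.

(3) Let $B$ be such an algebra. It is complete and separated, being a direct summand of a finite free $A$-module. Let $b_1,\dots,b_n$ generate $B$ as an $A$-module. After multiplying them by a power of $\vp$, the module $P_0=A_0+\sum A_0b_i$ is a subring. It is open and bounded, so $B$ is a completion of itself and (1) applies.

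(4) We may take $\vp\in K$. Choose rings of definition $R\subseteq E$ and $S\subseteq F$, topologically of finite type over $K^\circ$, such that $R$ maps into $S$. Choose $A_0$ containing the image of $R$, which is a bounded subring. Then $A\,\wh\otimes_E\,F=A_S$, and the rigid case of Theorem \ref{main} applies.
\end{proof}

\section{Stably uniform rings}

In this section all models are those of the algebraic case. We shall use the reduced fibre theorem (\cite{BLR}, Theorem 2.1$'$), which we state in terms of affine charts.

\begin{thm}[Reduced fibre theorem]\label{rft}
Let $R\to S$ be a morphism of models such that $R[1/\vp]\to S[1/\vp]$ is flat with geometrically reduced fibres. There exist an admissible sequence in $R$ and, for each chart $R_j$,
\begin{enumerate}
\item a faithfully flat $R_j$-algebra $R'_j$ of finite type, such that $R'_j[1/\vp]$ is \'etale over $R_j[1/\vp]$;
\item a finite homomorphism $S\otimes_RR'_j\to S'_j$, bijective after inverting $\vp$, such that $S'_j$ is flat over $R'_j$ with geometrically reduced fibres.
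\end{enumerate}
\end{thm}

We first see that the two kinds of flat morphisms in this theorem preserve uniformity. Both arguments are classical. For finite \'etale algebras, compare \cite{KL}, Proposition 2.8.16.

\begin{prop}\label{closure}
Let $R\to S$ be a flat morphism of models. Let $C$ be a reduced torsion-free $R$-algebra, integrally closed in $C[1/\vp]$, and put $D=C\otimes_RS$.
\begin{enumerate}
\item If $R\to S$ has geometrically reduced fibres, then $D$ is integrally closed in $D[1/\vp]$.
\item If $S[1/\vp]$ is \'etale over $R[1/\vp]$, then the integral closure of $D$ in $D[1/\vp]$ is contained in $\vp^{-N}D$ for some $N$.
\end{enumerate}
\end{prop}

\begin{proof}
Notice that $D$ is torsion-free, by flatness.

(1) A reduced ring of finite type over $\ZZ$ has finite normalization. So $C$ is a filtered union of noetherian $R$-subalgebras $C'$ which are integrally closed in $C'[1/\vp]$, and we may assume that $C$ is noetherian.

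Recall that a torsion-free noetherian ring $G$ is integrally closed in $G[1/\vp]$ if and only if $G_\pp$ is a discrete valuation ring for each associated prime $\pp$ of $G/\vp G$. Indeed, these are the associated primes of $G[1/\vp]/G$, which gives the ``if'' part. For the converse, write $\pp=\{c\in G:cz\in G\}$ with $z\in G[1/\vp]$. Since $z$ is not integral over $G_\pp$, one cannot have $z\pp G_\pp\subseteq\pp G_\pp$. Hence $z\pp G_\pp=G_\pp$, so $\pp G_\pp$ is invertible and $G_\pp$ is a discrete valuation ring.

Let $\qq$ be an associated prime of $D/\vp D$. By flatness, it lies over an associated prime $\pp$ of $C/\vp C$, and it is an associated point of the fibre over $\pp$ (\cite{Matsumura}, Theorem 23.2). This fibre is reduced, so $\qq D_\qq=\pp D_\qq$. Since $C_\pp$ is a discrete valuation ring, this ideal is generated by a non-zero-divisor. So $D_\qq$ is a discrete valuation ring.

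(2) Let us see first that $R\to S$ is quasi-finite. The minimal primes of $S$ do not contain $\vp$, so their residue fields are algebraic over those of their images in $\Spec R$. For a prime $\qq$ of $S$ over $\pp$, the dimension inequality then gives $\dim S_\qq\leq\dim R_\pp$. By flatness, $\dim S_\qq/\pp S_\qq=0$ (\cite{Matsumura}, Theorems 15.5 and 15.1).

By the local structure of quasi-finite morphisms (\cite{Stacks}, Tag 00UJ), there are finitely many \'etale $R$-algebras $R'$ and direct factors $S'$ of $S\otimes_RR'$, finite over $R'$, such that the schemes $\Spec S'$ cover $\Spec S$. The vanishing of an element of $D[1/\vp]/D$ can be checked on this \'etale covering. Moreover $C\otimes_RR'$ is reduced, and it is integrally closed in $(C\otimes_RR')[1/\vp]$ by (1). So we may assume that $S$ is finite and locally free over $R$.

The trace form $S\to\Hom_R(S,R)$ is bijective after inverting $\vp$, so its cokernel is killed by some $\vp^N$. The same then holds for $D\to\Hom_C(D,C)$. Let $z\in D[1/\vp]$ be integral over $D$. For $y\in D$, the trace of $zy$ is integral over $C$, because it becomes a sum of conjugates of $zy$ after splitting the finite \'etale algebra $D[1/\vp]$. So this trace belongs to $C$. Thus $z$ defines an element of $\Hom_C(D,C)$, and $\vp^Nz\in D$.
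\end{proof}

\begin{cor}\label{flatuniform}
Let $A$ be a uniform Tate ring, $R\to A_0$ a homomorphism and $R\to S$ a flat morphism of models. If $R\to S$ has geometrically reduced fibres, or is \'etale after inverting $\vp$, then $A_S$ is uniform.
\end{cor}

\begin{proof}
The ring $C=A^\circ$ is a ring of definition. It is reduced and integrally closed in $A$. Put $D=C\otimes_RS$, so that $A_S=\wh D[1/\vp]$. By Proposition \ref{closure}, the integral closure of $D$ in $D[1/\vp]$ lies in some $\vp^{-N}D$. Let $b\in A_S$ be power-bounded and choose $z\in D[1/\vp]$ with $b-z\in\wh D$. Then $z$ is power-bounded in $A_S$, so $(\vp z)^k$ maps into $\wh D$ for some $k>0$. Since $Q(D)=Q(\wh D)$, this means that $(\vp z)^k\in D$. Hence $\vp z\in\vp^{-N}D$ and $b\in\vp^{-N-1}\wh D$.
\end{proof}

\begin{thm}\label{uniform}
Let $A$ be a stably uniform Tate ring and let $P$ be a flat $A$-algebra of finite presentation with geometrically reduced fibres. Then every completion of $P$ is stably uniform. In particular, the rings $A\langle T_1,\dots,T_n\rangle$ and all finite \'etale $A$-algebras are stably uniform.
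\end{thm}

\begin{proof}
By Proposition \ref{descent}, a completion of $P$ is of the form $A_S$, where $R[1/\vp]\to S[1/\vp]$ is flat with geometrically reduced fibres. By Proposition \ref{approx}, its rational localizations are of the same form. So it is enough to prove that such a ring $A_S$ is uniform.

Take $R_j$, $R'_j$ and $S'_j$ as in Theorem \ref{rft}. The last two are models, by flatness. The ring $A_{R_j}$ is a rational localization of $A$, hence it is uniform. Applying Corollary \ref{flatuniform} to $R_j\to R'_j$ and then to $R'_j\to S'_j$, we obtain that $A_{S'_j}$ is uniform.

Consider the homomorphisms
\[ Q\otimes_RS\to\prod_jQ\otimes_RS\otimes_RR_j\to\prod_jQ\otimes_RS\otimes_RR'_j\to\prod_jQ\otimes_RS'_j. \]
The ring $A$ is sheafy, because it is stably uniform (\cite{BV}, \cite{Mihara}). So $Q\otimes_RS\to\prod_jQ\otimes_RS_j$ has negligible kernel, by Corollary \ref{exact}. It factors through the first homomorphism, whose kernel is therefore negligible. The second homomorphism is injective, by faithful flatness. The third is an isogeny, because $S\otimes_RR'_j\to S'_j$ is a finite homomorphism of noetherian rings which is bijective after inverting $\vp$. Hence the kernel of the composition is killed by some $\vp^M$.

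Choose $N$ such that, for every $j$, multiplication by $\vp^N$ sends the power-bounded elements of $A_{S'_j}$ into its ring of definition. If $b\in A_S$ is power-bounded, so are its images in the $A_{S'_j}$. Then the class of $\vp^Nb$ in $Q\otimes_RS$ belongs to the kernel of the composition. Thus $\vp^{M+N}b$ lies in the ring of definition of $A_S$, and $A_S$ is uniform.
\end{proof}

\section{Fibered products of adic spaces}

Let $(A,A^+)$ be a pair with $A$ a Tate ring. We say that a morphism $(A,A^+)\to(B,B^+)$ is \emph{elementary} if it is of one of the following types: a rational localization; a finite \'etale algebra, with $B^+$ the integral closure of $A^+$; or the closed unit disc $(A\langle T\rangle,A^+\langle T\rangle)$. By Corollary \ref{examples}, any finite composition of elementary morphisms which starts at a sheafy ring passes only through sheafy rings, so it defines a morphism of adic spaces. The following definition therefore needs no hypothesis on the base.

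\begin{defn}
A morphism of analytic adic spaces is \emph{smooth} if, locally on the source and the target, it is given by a finite composition of elementary morphisms. It is \emph{\'etale} if only the first two types are needed.
\end{defn}

\begin{thm}\label{products}
Let $Y\to X$ and $Z\to X$ be morphisms of analytic adic spaces. The fibered product $Y\times_XZ$ exists in the category of adic spaces in each of the following cases:
\begin{enumerate}
\item $Y\to X$ is smooth (resp. \'etale). Then $Y\times_XZ\to Z$ is smooth (resp. \'etale).
\item $Y\to X$ is a flat morphism of rigid spaces over a non-archimedean field $K$.
\end{enumerate}
In particular, the product over $K$ of any rigid space and any adic space over $K$ exists.
\end{thm}

\begin{proof}
By gluing, we may assume that $X$, $Y$ and $Z$ are adic spectra of sheafy Tate rings $E$, $F$ and $A$. We may also assume that $E\to F$ is a composition of elementary morphisms in case (1), and a flat morphism of affinoid algebras in case (2). Put $B=A\,\wh\otimes_E\,F$, and let $B^+$ be the smallest ring of integral elements containing the images of $A^+$ and $F^+$. In case (1), $(A,A^+)\to(B,B^+)$ is a composition of elementary morphisms of the same types. In both cases $B$ is sheafy, by Corollary \ref{examples}. Morphisms from an adic space $W$ to the adic spectrum of a complete sheafy pair correspond to continuous homomorphisms from that pair to $(\OO_W(W),\OO_W^+(W))$ (\cite{Hu2}, Proposition 2.1). So $\Spa(B,B^+)$ is the fibered product, by the universal property of the completed tensor product.
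\end{proof}

To conclude, let us see that the finiteness hypotheses cannot be removed, even for a base change as simple as an extension of the ground field.

\begin{ejem}\label{field}
Let $K$ be a complete non-archimedean field and let $r>0$ be a real number such that $r^k\notin|K^\times|$ for all integers $k\neq0$. For example, take $K=\mathbb Q_p$ or $K=\mathbb C_p$, and $r=p^{\sqrt2}$. Let $L$ be a complete extension of $K$ containing an element $c$ with $|c|=r$. We construct a sheafy Banach $K$-algebra $A$ such that $A\,\wh\otimes_K\,L$ is not sheafy.

For $k\in\ZZ$, let $\ell(k)$ be the least number of terms in an expression of $k$ as a sum of numbers $\pm2^i$, $i\geq0$. The function $\ell$ is subadditive, $\ell(\pm2^i)=1$, and $2^{\ell(k)}\leq2|k|$ for $k\neq0$. It is unbounded, because the integers with $\ell(k)\leq m$ fill at most $(2n+1)^m$ residue classes modulo $2^n$. Let $A$ be the completion of $K[x^{\pm1}]$ for the submultiplicative norm
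\[ \Bigl\|\sum a_kx^k\Bigr\|=\max_k|a_k|\,r^k\,2^{\ell(k)}. \]

Let $v\in\Spa(A,A^\circ)$ and $a\in K^\times$. If $|a|r^k<1$, the monomial $ax^k$ is topologically nilpotent, so $v(ax^k)<1$. If $|a|r^k>1$, the same applies to its inverse. If $|a|r^k=1$, then $k=0$ and $v(a)=1$. Thus $v$ orders the monomials according to the numbers $|a|r^k$. Monomials with different exponents have different values, so this determines $v$ on the dense subring $K[x^{\pm1}]$, hence on $A$ (\cite{Hu1}, Proposition 3.9). Therefore $\Spa(A,A^\circ)$ is a single point, and $A$ is sheafy.

Put $y=x/c$. Then $B=A\,\wh\otimes_K\,L$ is the completion of $L[y^{\pm1}]$ for the norm $\|\sum b_ky^k\|=\max_k|b_k|2^{\ell(k)}$. The elements $y^{\pm2^i}$ form a bounded subset of $B$. For each $k\in\ZZ$ choose $i$ with $2^i\geq|k|$, and write
\[ y^k=y^{-2^i}\cdot y^{2^i+k}=y^{2^i}\cdot(y^{-1})^{2^i-k}. \]
These formulas show that $\{y^k\}_{k\in\ZZ}$ is bounded in $B\langle y\rangle$ and in $B\langle1/y\rangle$. But it is not bounded in $B$, since $\ell$ is unbounded. So $B\to B\langle y\rangle\times B\langle1/y\rangle$ is not a topological embedding, and $B$ is not sheafy.
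\end{ejem}

\end{document}
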